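\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Res}{\operatorname*{Res}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Cyclic elements with random potential\\ and Langlands duality}
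\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $\fg$ be a simple Lie algebra over $\CC$, of rank $r$ and Coxeter number $h$, with Cartan subalgebra $\fh$ and Chevalley generators $e_i,f_i$. Let $e=\sum e_i$, and let $F$ be a non-zero real lowest root vector. For $z\ne0$,
$$\Lambda(z)=e+zF$$
is a {\em cyclic element}, associated with the principal nilpotent element $e$. It is regular semisimple by a theorem of Kostant \cite{K1}. This allowed Drinfeld and Sokolov \cite{DS} to diagonalize the Lax operator
\begin{equation}\label{lax}
\frac{d}{dx}-\xi(x)-\Lambda(z),\qquad \xi(x)\in\fh,
\end{equation}
as a formal series at $z=\infty$, and so to construct their integrable hierarchies. Elashvili, Kac and Vinberg \cite{EKV} found all nilpotent elements which admit a semisimple cyclic element.

The formal diagonalization does not tell us how the solutions of (\ref{lax}) grow for a finite $z$, or where its spectrum lies. In the present paper we answer both questions exactly, for every $\fg$ and every $z$, when $\xi$ is white noise. This is the thermal equilibrium of the modified Drinfeld--Sokolov hierarchy, namely the Gibbs measure of the Hamiltonian $\frac12\int(\xi,\xi)\,dx$. The answer is given by the cyclic element of the Langlands dual Lie algebra.

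Fix an invariant form $(.,.)$ on $\fg$, positive on $\fh_\RR$, a number $\hbar>0$ and a vector $\mu\in\fh_\RR$. Let $X_x=\beta_x+\mu x$, where $\beta$ is a two-sided Brownian motion in $\fh_\RR$ with $\EE(\beta_x,H)^2=\hbar|x|(H,H)$. Let $G$ be the simply connected group of $\fg$. The {\em transfer matrix} $g(b,a;z)\in G$ is the solution of the Stratonovich equation in $b$
\begin{equation}\label{sde}
dg=\big(\Lambda(z)\,db+\circ\, dX_b\big)g,\qquad g(a,a;z)=1 .
\end{equation}
Let $V_i$ be the fundamental module with highest weight $\omega_i$. The {\em Lyapunov vector} is the dominant vector $\gamma(z)\in\fh_\RR$ such that almost surely
$$(\omega_i,\gamma(z))=\lim_{L\to\infty}L^{-1}\log\|g(L,0;z)\|_{V_i},\qquad i=1,\dots,r.$$
The Lyapunov exponents in any $\fg$-module are the values of its weights on $\gamma(z)$. Clearly, $\gamma(\bar z)=\gamma(z)$.

Put $d_i=(\alpha_i,\alpha_i)/2$ and $\alpha_i^\vee=\alpha_i/d_i$. The dual Lie algebra $\check\fg$ has Cartan subalgebra $\fh$, simple roots $\alpha_i^\vee$, simple coroots $\alpha_i$, and the same Weyl group $W$. Normalize its cyclic element $\check e+\check F$ to have the same image in $\fh/W$ as $e+F$. This is possible, since all invariants of degree less than $h$ vanish on cyclic elements. In the $i$-th fundamental module of $\check\fg$ consider the equation
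\begin{equation}\label{fg}
\Big(\hbar z\frac{d}{dz}+\mu+\check e+z\check F\Big)\Psi=0 .
\end{equation}
For $\mu=0$ this is the rigid connection of Frenkel and Gross \cite{FG}. Let $Z_i(z)$ be the highest weight coordinate of the solution which decays fastest along the positive imaginary axis. Our main result (Theorem \ref{main} and Remark \ref{allmu}) is the formula
\begin{equation}\label{formula}
(\omega_i,\gamma(z))=-\hbar d_i\,\Re\frac{zZ_i'(z)}{Z_i(z)},\qquad \Im z\ge0,\quad z\neq0 .
\end{equation}
For $\hbar=0$ the growth of solutions is read off from the eigenvalues of $\mu+\Lambda(z)$. Thus the noise replaces this eigenvalue problem by a differential equation in the spectral parameter, and replaces $\fg$ by $\check\fg$.

For $\fg=\mathfrak{sl}_2$ the operator (\ref{lax}) is the continuous form of Dyson's disordered chain \cite{D}. Here $Z_1$ is a Bessel function, and the exact solution is due to Ovchinnikov--Erikhman \cite{OE} and Bouchaud--Comtet--Georges--Le Doussal \cite{BCGL}; see \cite{CLTT} for other models of rank one. In higher rank whole Lyapunov spectra have been computed for noise invariant under a large compact group, as in \cite{N} and recently in \cite{G}. Our noise has no such symmetry. For $\mathfrak{sl}_n$, equation (\ref{sde}) with positive entries is the periodic O'Connell--Yor polymer, whose stationary measures are described in \cite{CGS}. The triangular case $z=0$ is related to Whittaker functions in \cite{BO}, \cite{C}. We know of no earlier computation of the Lyapunov vector of (\ref{sde}) for an arbitrary $\fg$.

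In Section \ref{s1} we attach to (\ref{lax}) one Weyl function $m_i(z)$ for each node of the Dynkin diagram. We show that its poles lie on a real half-line, and that adjacent nodes have opposite half-lines. In Section \ref{s2} we pass to an infinite interval.

In Section \ref{s3} we find the joint law of the Weyl functions. They turn out to be {\em independent}, and each is the Stieltjes transform of a gamma random measure (Theorem \ref{gamma}). A related phenomenon for certain random Jacobi matrices was found in \cite{NTT}.

In Section \ref{s4} we deduce (\ref{formula}), and in Section \ref{s5} we compute the density of states. In particular, Dyson's singularity at $z=0$ occurs for every $\fg$, with constants given by the Weyl vector $\rho$ (Theorem \ref{dos}). All proofs are uniform in $\fg$.

We use the following notation. We identify $\fh$ with $\fh^*$ by $(.,.)$, put $a_{ji}=(\alpha_j^\vee,\alpha_i)$, and write $i\sim j$ for adjacent nodes. The Borel subgroup is $B$, the opposite unipotent subgroup is $N_-$, and $x_j(t)=\exp(te_j)$. The highest vector of $V_i$ is $v_i$, and $v_i^*$ is the corresponding coordinate. We assume that $r\ge2$; for $r=1$ the only change is an additional term, linear in $z$, in (\ref{riccati}) and in the equations derived from it.

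\section{Positivity of the transfer matrix}\label{s1}

For $g\in G$ and $j\sim i$ let
$$\Delta_i(g)=v_i^*(gv_i),\qquad m_i(g)=\frac{v_i^*(e_igv_i)}{\Delta_i(g)},\qquad
c_{ij}(g)=\frac{v_i^*(e_ie_jgv_i)}{|a_{ji}|\,\Delta_i(g)} .$$
The functions $m_i$ and $c_{ij}$ depend only on the line through $gv_i$. They are regular on the big cell $N_-\subset G/B$, and $m_i$ is a character $N_-\to\CC$. For $u=\exp(\sum m_lf_l+y[f_j,f_i]+\cdots)$ we have $c_{ij}=\frac12m_im_j+y$ and $c_{ji}=\frac12m_im_j-y$. Hence
\begin{equation}\label{plucker}
c_{ij}+c_{ji}=m_im_j .
\end{equation}

In this section $X$ is any continuous path in $\fh_\RR$. Then (\ref{sde}) means that
\begin{equation}\label{path}
g(b,a;z)=e^{X_b}\,n(b,a;z)\,e^{-X_a},\qquad \partial_bn=\big(\Ad(e^{-X_b})\Lambda(z)\big)n,\quad n(a,a;z)=1.
\end{equation}
Let $\dot w_0$ be the standard lift of the longest element $w_0\in W$. By \cite[Theorem 5.8]{BZ}, all polynomials $\Delta_i(x_{i_1}(t_1)\cdots x_{i_k}(t_k)\dot w_0)$ have non-negative coefficients. We denote by $\Delta_i(z;b,a)$, $m_i(z;b,a)$, $c_{ij}(z;b,a)$ the values of the above functions at $g(b,a;z)\dot w_0$. The zeros of $\Delta_i(z;b,a)$ are the {\em eigenvalues of colour $i$} of (\ref{lax}) on $[a,b]$, and the $m_i(z;b,a)$ are its {\em Weyl functions}.

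There are two ways to choose signs $\eps_i=\pm1$ so that $\eps_i=-\eps_j$ for $i\sim j$. Given such a choice, let $U_i$ be the complement in $\CC$ of the half-line $\eps_iz\le0$. Let $\cS_i$ be the cone of functions on $U_i$ of the form
\begin{equation}\label{cbf}
f(z)=c+c'\eps_iz+\int_0^\infty k^i_z(s)\,d\nu(s),\qquad k^i_z(s)=\frac{\eps_iz}{\eps_iz+s},
\end{equation}
where $c,c'\ge0$ and $\nu$ is a positive measure. These are the complete Bernstein functions of $\eps_iz$, and we recall their properties \cite[Ch.~6, 7]{SSV}. The function $f$ determines $c,c',\nu$. If $\eps_iz_1>0$, then
\begin{equation}\label{dom}
|f(z)|\le C(z/z_1)f(z_1),
\end{equation}
where $C$ is locally bounded and independent of $f$. Hence a subset of $\cS_i$ which is bounded at $z_1$ is a normal family. The cone $\cS_i$ is closed under pointwise limits, and the measures then converge vaguely on $(0,\infty)$.

\begin{proposition}\label{pos}
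For one of the two choices of signs the following holds for all continuous paths $X$ and all $a<b$.
\begin{enumerate}
\item[(a)] $\Delta_i(0;b,a)\ge c\exp(-C\max_{[a,b]}|X_x-X_a|)$, where $c,C>0$ depend only on $\fg$ and $b-a$.
\item[(b)] The functions $m_i(z;b,a)$ and $c_{ij}(z;b,a)$ lie in $\cS_i$.
\item[(c)] For $z\in U_i$ we have
$$\Delta_i(z;b,a)=\Delta_i(0;b,a)\exp\int_a^b\big(m_i(z;x,a)-m_i(0;x,a)\big)dx .$$
In particular, all eigenvalues of colour $i$ satisfy $\eps_iz<0$.
\end{enumerate}
\end{proposition}

For the proof we approximate the transfer matrix by rational loops, described by their poles and residues, as in \cite{FKMM}. Total positivity of loops in type $A$ is studied in \cite{LP}.

A {\em configuration} is a finite set of distinct points $p_k\in\CC^\times$ with colours $i_k\in\{1,\dots,r\}$ and weights $w_k\in\CC$. Put $\varphi_k(z)=w_kz/(z-p_k)$. There is a unique rational function $u:\mathbb P^1\to N_-$, regular outside the $p_k$, such that $u(0)=1$ and $u\exp(-\varphi_kf_{i_k})$ is regular at $p_k$ for each $k$.

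Indeed, write $\log u=Y_1+\dots+Y_{h-1}$, where $Y_l$ lies in the span of the root vectors of height $-l$. The corresponding component of $\log(u\exp(-\varphi_kf_{i_k}))$ is $Y_l-\Phi_{kl}$, where $\Phi_{kl}$ is a Lie polynomial in $\varphi_kf_{i_k},Y_1,\dots,Y_{l-1}$. So our conditions amount to the recursion
\begin{equation}\label{rec}
Y_l(z)=\sum_k\Res_{y=p_k}\frac{z\,\Phi_{kl}(y)}{y(z-y)}\,dy .
\end{equation}
It shows that $Y_l$ is rational in the $p_k$, and is a homogeneous polynomial of degree $l$ in the weights.

Call a configuration {\em positive} if $\eps_{i_k}p_k<0$ and $w_k>0$ for all $k$. Let $N_-^{\ge0}$ be the closed semigroup generated by the $\exp(tf_i)$, $t\ge0$. Let $\cP$ be the set of loops $u_0u(z)$, where $u_0\in N_-^{\ge0}$ and $u$ comes from a positive configuration. For such a loop
$$m_i=m_i(u_0)+\sum_{i_k=i}\varphi_k\in\cS_i .$$
Let $\overline{\cP}$ be the closure of $\cP$ in $N_-(\RR[[z]])$ for coefficientwise convergence. We regard it as a set of formal arcs in $G/B$.

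\begin{lemma}\label{xj}
\begin{enumerate}
\item[(a)] $x_j(t)\overline{\cP}\subset\overline{\cP}$ for all $j$ and all $t\ge0$.
\item[(b)] $c_{ij}(u)\in\cS_i$ for all $u\in\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $n\in N_-$ as $n^{(j)}\exp(m_jf_j)$, where $n^{(j)}$ lies in the kernel of $m_j$. This kernel is normalized by $x_j(t)$. A computation in $SL_2$ gives
\begin{equation}\label{sl2}
\begin{gathered}
x_j(t)\,n=\hat n\,(1+tm_j)^{\alpha_j^\vee}\,x_j\Big(\frac{t}{1+tm_j}\Big),\\
\hat n=x_j(t)n^{(j)}x_j(-t)\,\exp\Big(\frac{m_j}{1+tm_j}f_j\Big).
\end{gathered}
\end{equation}
Moving $x_j(t)$ through a product of generators by this rule, we see that $n\mapsto\hat n$ preserves $N_-^{\ge0}$ for $t\geq0$.

Let $u\in\cP$. We exclude the finitely many $t>0$ for which $1+tm_j(u)$ vanishes at a pole of colour different from $j$, and examine the poles of $\hat u$.

The rational function $m_j/(1+tm_j)$ of $\eps_jz$ is constant or preserves the upper half-plane, and it is finite and non-negative on $[0,\infty]$. Hence its poles are simple, satisfy $\eps_jp<0$, and have positive weights. The factor $u^{(j)}$ is regular at these points and at the old poles of colour $j$. So the old poles of colour $j$ disappear, and the new ones have the required form.

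Near a pole $p$ of colour $i\ne j$ write $u=n\exp(\varphi f_i)$ with $n$ regular. Since $[e_j,f_i]=0$, formula (\ref{sl2}) gives
$$\hat u=\hat n\exp\big((1+tm_j)^{-a_{ji}}\varphi f_i\big).$$
Thus the weight of $p$ is multiplied by $(1+tm_j(p))^{-a_{ji}}$. This factor is $1$ unless $i\sim j$. If $i\sim j$, then $\eps_jp>0$, so $m_j(p)\ge0$ and the factor is positive. Hence $\hat u\in\cP$, and (a) follows by continuity.

For $i\sim j$, the derivative of $m_i(\hat u)$ at $t=0$ is $|a_{ji}|c_{ij}(u)$. Therefore
$$c_{ij}(u)=c_{ij}(u(0))+\sum_{i_k=i}m_j(p_k)\varphi_k .$$
The first term is the coefficient of $f_jf_iv_i$ in $u(0)v_i$, which is non-negative. This proves (b).
\end{proof}

\begin{lemma}\label{x0}
For one of the two choices of signs, $\exp(tzF)\overline{\cP}\subset\overline{\cP}$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Let $\fm$ be the span of the derivatives $u'(0)$ over all complex configurations. By translation in $z$, it contains all values of the functions $u^{-1}u'$, hence also their residues. Configurations with one point give $f_i\in\fm$. Add to the configuration of $u$ a point $p$ of colour $i$ and weight $w$. The logarithmic derivative of the new loop has residue
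$$-wp\,[f_i,u(p)^{-1}u'(p)]+O(w^2)$$
at $p$. Hence $[f_i,\fm]\subset\fm$, and $\fm=\fn_-$.

Positive configurations are Zariski dense. So the $F$-component of $u'(0)$, which is real for them, is non-zero for one of them. The substitution $z\mapsto-z$ changes its sign and interchanges the two choices of the $\eps_i$. Thus for one choice there is a positive configuration $(q_k,w_k')$ whose loop $u^\infty$ satisfies $Y^\infty_{h-1}(z)=zF+O(z^2)$.

Let $u\in\cP$ and $t>0$. As $F$ is central in $\fn_-$, we may assume that $u(0)=1$. Add to the configuration $(p_k,w_k)$ of $u$ the distant points $q_k/\delta$ with weights $\lambda w_k'$, where $\lambda>0$ and $\delta>0$ is small. We get a loop $u^\delta\in\cP$ whose components $Y_l^\delta$ are polynomials in $\lambda$ of degree at most $l$. By homogeneity, the coefficient of $\lambda^l$ is $Y^\infty_l(\delta z)$.

Compute the residues in (\ref{rec}) over small circles around the $p_k$, and over $\delta^{-1}$ times small circles around the $q_k$. Induction on $l$ shows that the coefficients of the powers of $\lambda$ in $Y_l^\delta$ remain bounded as $\delta\to0$, both on compact subsets of $\CC\setminus\{p_k\}$ and on $\delta^{-1}$ times compact subsets of $\CC^\times\setminus\{q_k\}$. On the former sets the distant circles contribute $O(\delta)$. So, again by induction, all coefficients of $Y_l^\delta-Y_l$ are $O(\delta)$ there.

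Now take $\lambda=(t/\delta)^{1/(h-1)}$. As $\delta\to0$, the only term of $\log u^\delta-\log u$ which survives is $\lambda^{h-1}Y^\infty_{h-1}(\delta z)\to tzF$. Hence $u^\delta\to\exp(tzF)u$.
\end{proof}

We fix this choice of signs for the rest of the paper.

\begin{proof}[Proof of Proposition \ref{pos}]
(a) Expand $n(b,a;0)$ in iterated integrals of the positive functions $e^{-(\alpha_j,X_x)}$. They enter $\Delta_i(n\dot w_0)$ with the coefficients $v_i^*(e_{i_1}\cdots e_{i_k}\dot w_0v_i)$, which are non-negative and not all zero.

(b) By (\ref{path}), $n(b,a;z)$ is a limit of products of elements $x_j(t)$ and $\exp(tzF)$ with $t>0$. For $u_0\in N_-^{\ge0}$ we have $\Delta_i(n(b,a;0)u_0)\ge1$ by (\ref{sl2}), so passing to the limit does not take us out of the big cell. Also, $\exp\fh_\RR$ preserves $\cP$. Hence $g(b,a;z)u_0B\in\overline{\cP}$ by the two lemmas. Take $u_0=\exp(s\sum f_i)$ and let $s\to+\infty$, so that $u_0B\to\dot w_0B$. In view of (a), we get $g(b,a;z)\dot w_0B\in\overline{\cP}$.

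Thus $m_i$ and $c_{ij}$ are convergent power series in $\zeta=\eps_iz$ which are coefficientwise limits of functions
$$c+\zeta\int_{[0,\infty)}\frac{d\tau(y)}{1+y\zeta},\qquad c\ge0,\quad\tau\ge0 .$$
Up to sign, the coefficients of positive powers of $\zeta$ are the moments of $\tau$. Stieltjes moment sequences form a closed cone, and a measure whose moments grow at most geometrically has compact support. So the limits have the same form, and lie in $\cS_i$.

(c) By (\ref{path}) and (b), for $z\in U_i$ and for $z=0$ we have
\begin{equation}\label{ode}
\partial_b\big(e^{-(\omega_i,X_b)}\Delta_i(z;b,a)\big)=m_i(z;b,a)\,e^{-(\omega_i,X_b)}\Delta_i(z;b,a).
\end{equation}
The coefficient is locally bounded in $b>a$, by (a) and (\ref{dom}). In the expansion of $\Delta_i(n\dot w_0)$, the terms containing $z^l$ have $lh$ more integrations than the terms without $z$. Hence $\Delta_i(z;b,a)/\Delta_i(0;b,a)\to1$ as $b\to a$, and (c) follows.
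\end{proof}

\section{Stationary Weyl functions}\label{s2}

From now on $X$ is the Brownian motion of the Introduction. In this section the drift $\mu$ is arbitrary.

Let $z\ne0$. The entries of $g(1,0;z)$ have moments of all orders. By (\ref{path}), the support of its law is stable under multiplication by $\exp\fh_\RR$ and contains the sets $e^{t\Lambda}\exp(\fh_\RR)e^{(1-t)\Lambda}$, $0\le t\le1$. The Lie algebra of the Zariski closure of the group generated by this support contains $\fh$ and $[\Lambda,\fh]$, hence all $e_i$ and $F$, hence equals $\fg$. So the action on $V_i$ (on its real form, if $z$ is real) is proximal and strongly irreducible. Furstenberg's theory (\cite[Part A, Ch.~III]{BL}, \cite[Ch.~4]{BQ}) then gives the following.
\begin{enumerate}
\item[(F1)] For each non-zero $v\in V_i$, $L^{-1}\log\|g(L,0;z)v\|\to(\omega_i,\gamma(z))$ almost surely.
\item[(F2)] There is a random line $\ell_i(z)$ such that $g(0,-L;z)\ell\to\ell_i(z)$ in probability, uniformly in the line $\ell$. Its law is stationary for (\ref{sde}) and gives zero mass to each hyperplane.
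\end{enumerate}
Moreover, $L^{-1}\EE\log\|g(L,0;z)\|_{V_i}$ tends to $(\omega_i,\gamma(z))$, and decreases along $L=2^k$. Hence $(\omega_i,\gamma(z))$ is a subharmonic function on $\CC$.

By (F2) and Proposition \ref{pos}, the functions $m_i(z;0,-L)$ and $c_{ij}(z;0,-L)$ converge in probability to random elements $m_i(z)$ and $c_{ij}(z)$ of $\cS_i$. We call the $m_i(z)$ the {\em stationary Weyl functions}.

\begin{proposition}\label{mean}
\begin{enumerate}
\item[(a)] The functions $L^{-1}\int_1^Lm_i(z;x,0)\,dx$ converge in probability to a non-random function $M_i\in\cS_i$, and
$$(\omega_i,\gamma(z))=(\omega_i,\mu)+\Re M_i(z),\qquad z\in U_i .$$
\item[(b)] $\EE\,m_i(z)=M_i(z)$. For $\eps_iz>0$ we also have
$$\limsup_{L\to\infty} L^{-1}\int_1^L\EE\,m_i(z;x,0)\,dx\le M_i(z).$$
\item[(c)] $M_i(z)=O(|z|^{1/h})$ as $\eps_iz\to+\infty$. If $\mu$ is dominant, then $M_i(z)\to0$ as $\eps_iz\to+0$.
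\end{enumerate}
\end{proposition}

\begin{proof}
(a) By (F1) and (F2), $L^{-1}\log|\Delta_i(z;L,0)|\to(\omega_i,\gamma(z))$ in probability. By (\ref{ode}), the real parts of our functions therefore converge to $(\omega_i,\gamma(z)-\mu)$. These functions lie in $\cS_i$ and are real for $\eps_iz>0$, so they converge on all of $U_i$.

(b) Let $\eps_iz>0$. The inequality follows from (\ref{ode}) and the bound $\Delta_i\le C\|g\|$. Choose $\psi\in\ell_i(z)$ with $v_i^*(\psi)=1$, and put $\psi_x=g(x,0;z)\psi$. Passing to the limit in the inequality given by (\ref{ode}), we get $v_i^*(\psi_x)\ge e^{(\omega_i,X_x)}$ for $x\ge0$. So $m_i(\psi_x)$ is a continuous non-negative stationary process. Since $\psi$ is independent of the future increments, the argument of (a) shows that the time averages of this process tend to $M_i(z)$. By Birkhoff's theorem its mean is $M_i(z)$. The equality extends to $U_i$ by (\ref{dom}).

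(c) Let $\rho^\vee$ be the half-sum of the positive coroots. Then
\begin{equation}\label{scale}
\Ad(s^{\rho^\vee})\Lambda(s^hz)=s\Lambda(z),
\end{equation}
and this conjugation does not change $X$. After it, It\^o's formula for $\log\|g v\|$ bounds the growth rate by $C(1+s)$ for $|z|=1$. This gives the first claim. The cocycle for $z=0$ is triangular, so $\gamma(0)=\mu$ if $\mu$ is dominant. The second claim follows from the upper semicontinuity of $(\omega_i,\gamma(z))$ and from $M_i\ge0$.
\end{proof}

\section{The law of the Weyl functions}\label{s3}

From now on we assume that $\mu$ is dominant; see Remark \ref{allmu} for the general case. By Proposition \ref{mean}, the first two terms of (\ref{cbf}) vanish for $M_i$, hence almost surely for $m_i$. Thus
$$m_i(z)=\int k^i_z\,d\nu_i,\qquad M_i(z)=\int k_z^i\,d\bar\nu_i,\qquad\bar\nu_i=\EE\,\nu_i .$$
The goal of this section is the following theorem.

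\begin{theorem}\label{gamma}
The random measures $\nu_1,\dots,\nu_r$ are independent. Each $\nu_i$ is the gamma random measure with scale $\kappa_i=\hbar d_i$ and mean $\bar\nu_i$, that is, for all $f\ge0$,
$$\EE\exp\Big(-\int f\,d\nu_i\Big)=\exp\Big(-\frac1{\kappa_i}\int\log(1+\kappa_if)\,d\bar\nu_i\Big).$$
\end{theorem}

The measures $\bar\nu_i$ are computed in Section \ref{s5}. We need two lemmas. The first is a form of the usual $r$-matrix computation of Poisson brackets. For $P\in\fg$, let $P_+,P_0,P_-$ be its components in $\fn_+,\fh,\fn_-$.

\begin{lemma}\label{rmat}
Let $P(x)=\Ad g(x,a;z)P(a)$ and $Q(x)=\Ad g(x,a;y)Q(a)$. Then $P_0$ and $Q_0$ are continuously differentiable, and
$$(z-y)(P_0',Q_0)=\frac d{dx}\big(z(P_++P_0,Q)+y(P_-,Q)\big).$$
\end{lemma}

\begin{proof}
All the expressions involved are invariant under $\exp\fh$, so they may be differentiated as if $X=0$. Put $I=(P_0',Q_0)$, $J=(P_0,Q_0')=-([\Lambda(y),P_0],Q)$ and $T=([F,P],Q)$. Then $(P_0,Q)'=I+J$ and $(P,Q)'=(z-y)T$. Since $[F,\fg]\subset\fb_-$ and $[F,\fn_-]=0$, we have
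$$(P_+,Q)'=([e,P_0],Q)-y([F,P_+],Q)=-J-yT .$$
Hence $(P_-,Q)'=-I+zT$, and the lemma follows.
\end{proof}

The second lemma is the classical KMS identity for white noise. Let $D$ be the Malliavin derivative, normalized by $D_x\int(\phi,d\beta)=\phi(x)$, and let $\mathbb D^{1,2}$ be its domain \cite{Nu}. For a functional $A$ of the increments of $\beta$, let $A_t$ be the same functional of $\beta_{\cdot+t}$.

\begin{lemma}\label{kms}
Let $A,\Phi\in\mathbb D^{1,2}$. Suppose that $x\mapsto D_xA$ is absolutely continuous on $\RR$, that $\EE\int|\partial_xD_xA|^2dx<\infty$, and that $A_t$ has a derivative $\dot A$ in $L^2$ at $t=0$. Then
$$\EE(\dot A\,\Phi)=-\hbar\,\EE\int(\partial_xD_xA,D_x\Phi)\,dx .$$
\end{lemma}

\begin{proof}
By density we may assume that $\Phi$ is an $n$-fold Wiener integral with symmetric kernel $\phi$. Let $f$ be the $n$-th symmetric kernel of $A$. Then $\EE(A_t\Phi)=n!\hbar^n\langle f(x_1-t,\dots,x_n-t),\phi\rangle$. By symmetry its derivative at $t=0$ is $-n\cdot n!\hbar^n\langle\partial_1f,\phi\rangle$, which is the right-hand side.
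\end{proof}

\begin{proof}[Proof of Theorem \ref{gamma}]
Fix $i$. Choose nodes $j_1,\dots,j_n$, points $y_l$ with $\eps_{j_l}y_l>0$, and numbers $t_l\ge0$. Put
$$\Phi=\exp\Big(-\sum_lt_lm_{j_l}(y_l)\Big),\qquad K(z,y)=\frac{z\,m_i(y)-y\,m_i(z)}{z-y}.$$
We shall prove that, for $\eps_iz>0$ and $z\ne y_1,\dots,y_n$,
\begin{equation}\label{stein}
\EE\big((m_i(z)-M_i(z))\Phi\big)=-\kappa_i\sum_{j_l=i}t_l\,\EE\big(K(z,y_l)\Phi\big).
\end{equation}

{\em Step 1: a finite interval.} In this step all Weyl functions refer to $[a,b]$. Define $P(x),Q(x)\in\fg$ by
\begin{align*}
(P(x),\eta)&=\tfrac d{dt}\big|_{t=0}\log\Delta_i\big(g(b,x;z)e^{t\eta}g(x,a;z)\dot w_0\big),\\
(Q(x),\eta)&=\tfrac d{dt}\big|_{t=0}\,m_j\big(g(b,x;y)e^{t\eta}g(x,a;y)\dot w_0\big),
\end{align*}
where $\eta\in\fg$ and $\eps_jy>0$. They satisfy the hypothesis of Lemma \ref{rmat}. The Malliavin derivatives of $\log\Delta_i(z)$ and $m_j(y)$ are $P_0$ and $Q_0$ on $[a,b]$, and vanish outside. By Proposition \ref{pos}(a),(c), the denominators have negative moments of all orders. So these functionals and their derivatives have moments of all orders.

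At $x=a$ we have $P\in\fb_-$, $P_0=w_0\omega_i$ and $Q\in\fn_-$. At $x=b$ we have
$$P\in\omega_i+d_im_i(z)f_i+[\fn_-,\fn_-],\qquad Q_0=-m_j(y)\alpha_j .$$
Since $m_j$ is a character of $N_-$, at $x=b$ we also have $(Q,f_l)=\delta_{lj}$ and $(Q,[\fn_-,\fn_-])=0$. Hence Lemma \ref{rmat} gives
\begin{equation}\label{bracket}
\int_a^b(P_0',Q_0)\,dx=-\delta_{ij}d_iK(z,y).
\end{equation}

Let $z_0$ satisfy the same conditions as $z$, and put $A=\log\Delta_i(z)-\log\Delta_i(z_0)$. Then $D_xA$ vanishes at $x=a$ and $x=b$, so it is absolutely continuous on $\RR$. By (\ref{path}), $A$ is differentiable in $a$ and $b$, and
$$\dot A=m_i(z)-m_i(z_0)-\tilde m_i(z)+\tilde m_i(z_0),\qquad
\tilde m_i(z)=\frac{v_i^*\big(g(b,a;z)\,e\,\dot w_0v_i\big)}{\Delta_i(z;b,a)} .$$
This is also the derivative in $L^2$, since $A_t-A=\int_0^t(\dot A)_s\,ds$. By Lemma \ref{kms} and (\ref{bracket}),
\begin{equation}\label{finite}
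\EE(\dot A\,\Phi)=-\kappa_i\sum_{j_l=i}t_l\,\EE\big((K(z,y_l)-K(z_0,y_l))\Phi\big).
\end{equation}

{\em Step 2: the limit.} Let $\iota$ be the anti-automorphism which fixes all $e_l,f_l$ and acts by $-1$ on $\fh$. It takes $F$ to $(-1)^hF$. So it takes $g(b,a;z)$ to the transfer matrix $g(-a,-b;(-1)^hz)$ of the reversed path $x\mapsto X_{-x}$, which has drift $-\mu$. Therefore $\tilde m_i(z)$ is the Weyl function $m_{i^*}((-1)^hz;-a,-b)$ of the reversed path, where $\omega_{i^*}=-w_0\omega_i$. Note that $\eps_{i^*}=(-1)^h\eps_i$, since the involution $i\mapsto i^*$ has a fixed node exactly when $h$ is even.

Take $[a,b]=[-L,0]$. The four variables $m_i(z)$, $m_i(z_0)$, $\tilde m_i(z)$, $\tilde m_i(z_0)$ are non-negative. They converge in probability as $L\to\infty$, the last two after translating the interval to $[0,L]$. Apply Proposition \ref{mean}(b) to both paths. It gives a sequence $L\to\infty$ along which the sum of the four expectations is asymptotically at most the sum of the expectations of the limits. By the lemmas of Fatou and Scheff\'e, all four variables converge in $L^1$ along this sequence. By (\ref{dom}), so do the $m_i(y_l)$ with $j_l=i$.

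In particular, up to an arbitrarily small error in $L^1$, the variables $\tilde m_i$ depend only on the increments within a bounded distance of $a$. Similarly, the bounded variable $\Phi$ is approximated by functionals of the increments within a bounded distance of $b$. So their covariances tend to zero. In the limit, (\ref{finite}) holds for the stationary Weyl functions, with $\dot A$ replaced by $m_i(z)-m_i(z_0)-C$, where $C$ is a constant. Taking all $t_l=0$, we find $C=M_i(z)-M_i(z_0)$.

Now let $z_0\to0$. By Proposition \ref{mean}(c), $m_i(z_0)$ and $K(z_0,y_l)$ tend to zero in $L^1$. This proves (\ref{stein}).

{\em Step 3: the Laplace transform.} Put $\phi_j=\sum_{j_l=j}t_lk^j_{y_l}$, so that $\Phi=\exp(-\sum_j\int\phi_j\,d\nu_j)$. Since $K(z,y)=\int k_z^ik_y^i\,d\nu_i$, equation (\ref{stein}) says that
$$\EE\Big(\Phi\int k_z^i\,(1+\kappa_i\phi_i)\,d\nu_i\Big)=\EE\Phi\cdot\int k^i_z\,d\bar\nu_i .$$
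By the uniqueness in (\ref{cbf}), $\EE(\Phi\nu_i)=\EE\Phi\cdot(1+\kappa_i\phi_i)^{-1}\bar\nu_i$. Replacing each $t_l$ by $\tau t_l$, we obtain
$$\frac d{d\tau}\log\EE\,\Phi^\tau=-\sum_i\int\frac{\phi_i\,d\bar\nu_i}{1+\tau\kappa_i\phi_i}.$$
Integration over $[0,1]$ shows that the variables $m_j(y)$ have the same joint law as they would have for independent gamma measures. These variables determine the measures $\nu_j$.
\end{proof}

In particular, $\EE|m_i(z)-M_i(z)|^2=\kappa_i\int|k_z^i|^2d\bar\nu_i$. Since $k^2=k-z\,\partial k/\partial z$ for $k=k^i_z$, we get
\begin{equation}\label{var}
\EE\,m_i^2=M_i^2+\kappa_i(M_i-zM_i'),\qquad \eps_iz>0 .
\end{equation}

\section{The Lyapunov vector and the dual cyclic element}\label{s4}

For non-real $z$ put
$$\Omega(z)=\mu+\sum_iM_i(z)\alpha_i^\vee,\qquad \partial=\hbar z\frac d{dz}.$$
By Proposition \ref{mean}(a), $\gamma=\Re\Omega$. Objects attached to $\check\fg$ are marked by a check.

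\begin{theorem}\label{main}
\begin{enumerate}
\item[(a)] On the upper half-plane the operators
$$\partial+\check e+\Omega(z)\qquad\text{and}\qquad\partial+\mu+\check e+z\check F$$
are conjugate by a holomorphic function with values in $\check N_-$.
\item[(b)] In the $i$-th fundamental module of $\check\fg$, equation (\ref{fg}) has a unique, up to a factor, solution of fastest exponential decay along the positive imaginary axis. Its highest coordinate $Z_i$ satisfies
$$(\omega_i,\Omega)=-d_i\,\partial Z_i/Z_i .$$
\item[(c)] For all $z\ne0$ with $\Im z\ge0$ we have $Z_i(z)\ne0$, and the Lyapunov vector is given by (\ref{formula}).
\end{enumerate}
\end{theorem}

The function $\Omega$ has a jump across the whole real axis. We shall show that its Miura transform has none. Arguments of this kind are familiar from the loop equations of matrix models and from the theory of Miura opers \cite{F}.

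\begin{lemma}\label{loop}
The functions $C_{ij}=\EE\,c_{ij}$ lie in $\cS_i$. On the half-line $\eps_iz>0$ they tend to zero at $0$ and are $O(|z|^{2/h})$ at infinity. For non-real $z$,
\begin{equation}\label{Ti}
T_i:=M_i\big((\alpha_i,\Omega)-M_i\big)-d_i\,\partial M_i=\sum_{j\sim i}a_{ji}C_{ji} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\eps_iz>0$, and evaluate $m_i$ and $c_{ij}$ on the process $\psi_x$ from the proof of Proposition \ref{mean}(b). By (\ref{sde}),
\begin{equation}\label{riccati}
dm_i=\Big(\sum_{j\sim i}|a_{ji}|c_{ij}-m_i^2\Big)dx-m_i\circ d(\alpha_i,X_x).
\end{equation}
The It\^o correction is $\kappa_im_i\,dx$. The process is stationary, $m_i$ is square integrable, and $c_{ij}\ge0$. So we may take expectations. Using (\ref{var}), we obtain
\begin{equation}\label{Cij}
\sum_{j\sim i}|a_{ji}|C_{ij}=\EE\,m_i^2+\big((\alpha_i,\mu)-\kappa_i\big)M_i=M_i^2+(\alpha_i,\mu)M_i-d_i\,\partial M_i .
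\end{equation}
Since $\partial M_i\ge0$, the first two claims follow from Proposition \ref{mean}(c).

The equality of the outer terms of (\ref{Cij}) extends to $U_i$. For non-real $z$, (\ref{plucker}) and the independence of $m_i$ and $m_j$ give $C_{ij}=M_iM_j-C_{ji}$. Substituting this in (\ref{Cij}), we get (\ref{Ti}).
\end{proof}

\begin{lemma}\label{infty}
There is an element $\lambda\in\fh$, conjugate to $e+F$, such that $s^{-1}\Omega(s^hz)\to z^{1/h}\lambda$ as $s\to+\infty$, locally uniformly for $0<\arg z<\pi$. For these $z$ the vector $\Re(z^{1/h}\lambda)$ is strictly dominant.
\end{lemma}

\begin{proof}
The functions $s^{-1}\Omega(s^hz)$, $s\ge1$, form a normal family by Proposition \ref{mean}(c). Let $\Omega_\infty$ be the limit along a sequence $s\to\infty$. Excluding finitely many values of $\arg z$, we may assume that no root has purely imaginary value on the regular semisimple element $\Lambda(z)$.

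The lines $\ell_i(s^hz)$ define a random point of $G/B$. Let $\eta_s$ be its translate by $s^{\rho^\vee}$. By (\ref{scale}), the law of $\eta_s$ is stationary for (\ref{sde}) with $\Lambda(z)$ replaced by $s\Lambda(z)$. Dividing the generator by $s$, we see that every weak limit of these laws is invariant under the flow $\exp(t\Lambda(z))$. All trajectories of this flow converge to fixed points, so such a limit is carried by the $|W|$ fixed points.

For each of the $|W|$ elements $\lambda'\in\fh$ conjugate to $\Lambda(z)$, there is $u\in N_-$ with $\Lambda(z)=\Ad(u)(e+\lambda')$ \cite{K2}. Comparing the components in $\fh$ gives $\lambda'=\sum m_i(u)\alpha_i^\vee$. So the points $uB$ are distinct, and they are all the fixed points. In particular, all fixed points lie in the big cell.

On the other hand, $m_i(\eta_s)=s^{-1}m_i(s^hz)$ has variance $O(1/s)$ by Theorem \ref{gamma} and Proposition \ref{mean}(c). Hence $\sum m_i(\eta_s)\alpha_i^\vee\to\Omega_\infty(z)$ in probability. It follows that $\Omega_\infty(z)$ is conjugate to $\Lambda(z)$. By continuity, $\Omega_\infty(z)=z^{1/h}\lambda$ with a constant $\lambda$ conjugate to $e+F$.

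The real part of $\Omega_\infty(z)$ is dominant, being a limit of dominant vectors. As $\lambda$ is regular and $\arg z$ ranges over an open interval, it is strictly dominant. This determines $\lambda$ in its $W$-orbit, so the limit does not depend on the sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) We recall the canonical form of \cite[\S6]{DS}. Let $n_1\le\dots\le n_{r-1}<n_r=h$ be the degrees of $W$. Let $p_1,\dots,p_r=\check F$ be a basis of a complement to $[\check e,\check\fn_-]$ in $\check\fb_-$, where $p_k$ has height $1-n_k$. Every operator $\partial+\check e+b(z)$ with $b(z)\in\check\fb_-$ is conjugate, by a unique $\check N_-$-valued function, to an operator
$$\partial+\check e+\sum_kq_k(z)p_k .$$
The conjugating function and the $q_k$ are differential polynomials in $b$. The polynomial $q_k$ is homogeneous of weight $n_k$, where $\partial$ has weight $1$ and the component of $b$ of height $-l$ has weight $l+1$.

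Take $b=\Omega$. Conjugation by $\exp(y\check f_i)$ adds to the operator the term
$$-y\alpha_i+\big(y(\alpha_i^\vee,\Omega)-y^2-\partial y\big)\check f_i .$$
Fix a sign $\eps$, and apply this with $y=M_i/d_i$ for all $i$ with $\eps_i=-\eps$. These nodes are pairwise non-adjacent, so we get
\begin{equation}\label{half}
\partial+\check e+\mu+\sum_{\eps_j=\eps}M_j\alpha_j^\vee+\sum_{\eps_i=-\eps}d_i^{-2}\,T_i\check f_i .
\end{equation}
By (\ref{Ti}), the coefficients of (\ref{half}) are holomorphic outside the half-line $\eps z\le0$. Using both values of $\eps$, we conclude that the $q_k$ extend to holomorphic functions on $\CC^\times$.

Consider (\ref{half}) in the half-plane $\Re(\eps z)\ge0$, and use (\ref{dom}) and Cauchy's inequalities. The functions $M_j$, $T_i$ occurring in it, and all their $\partial$-derivatives, tend to zero as $z\to0$. At infinity they are $O(|z|^{1/h})$ and $O(|z|^{2/h})$ respectively. Hence $q_k$ is entire, $q_k=O(|z|^{n_k/h})$, and $q_k(0)$ is the coefficient of the canonical form of $\partial+\check e+\mu$. By Liouville's theorem, $q_k$ is constant for $k<r$, and $q_r=q_r(0)+cz$. Since $\check N_-$ fixes $\check F$, this is also the canonical form of $\partial+\mu+\check e+cz\check F$.

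To find $c$, divide $q_k(s^hz)$ by $s^{n_k}$ and let $s\to\infty$. The terms containing derivatives of $\Omega$ disappear. By Lemma \ref{infty}, the elements $\check e+z^{1/h}\lambda$ and $\check e+cz\check F$ are therefore conjugate. Our normalization of $\check F$ gives $c=1$.

(b) Put $\widetilde\Psi=z^{\rho/h}\Psi$, and use the variable $t=|z|^{1/h}$ on the positive imaginary axis. Then (\ref{fg}) becomes a linear system whose matrix tends, as $t\to\infty$, to
$$-(h/\hbar)\,e^{\pi\sqrt{-1}/2h}(\check e+\check F).$$
By Lemma \ref{infty}, its eigenvalue with the least real part is unique and simple, and corresponds to the highest weight $\omega_i/d_i$. By Perron's theorem \cite[Ch.~X]{H}, the exponential rates of solutions are the real parts of the eigenvalues, counted with multiplicity. So the solution of fastest decay is unique up to a factor.

Define $Z$ by $\partial Z=-d_i^{-1}(\omega_i,\Omega)Z$. The product of $Z$ and the highest vector is annihilated by $\partial+\check e+\Omega$. The conjugation of (a) turns it into a solution of (\ref{fg}) with the same highest coordinate $Z$. The conjugating function grows polynomially along the imaginary axis, so by Lemma \ref{infty} this solution has the fastest rate. Hence $Z$ is proportional to $Z_i$.

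(c) For $\Im z>0$ this follows from (b). The function $Z_i$ continues analytically across $\RR\setminus\{0\}$. A zero there would make $\Re(zZ_i'/Z_i)$ unbounded in the upper half-plane near that point, whereas $\gamma$ is locally bounded. So the right-hand side of (\ref{formula}), extended by the symmetry $z\mapsto\bar z$, is continuous on $\CC^\times$. It agrees with the subharmonic function $(\omega_i,\gamma(z))$ off the real axis. The value of a subharmonic function is the limit of its means over small discs, so the two agree on all of $\CC^\times$.
\end{proof}

\begin{remark}\label{allmu}
Formula (\ref{formula}) holds for all $\mu\in\fh_\RR$. Indeed, the elements $\check e+w\mu$, $w\in W$, are $\check N_-$-conjugate, so the right-hand side is $W$-invariant in $\mu$. If $(\alpha_i,\mu)<0$, consider the stationary process
$$y_x=e^{-(\alpha_i,X_x)}\Big/\int_{-\infty}^xe^{-(\alpha_i,X_t)}dt .$$
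The gauge transformation $\exp(-y_xf_i)$ preserves the Lyapunov vector and replaces $X_x$ by $X_x+\alpha_i^\vee\int_0^xy_t\,dt$. By the Brownian Burke theorem \cite{OY}, this is a Brownian motion with the same covariance and with drift $s_i\mu$. So the left-hand side is $W$-invariant too.
\end{remark}

\begin{example}
For $\fg=\mathfrak{sl}_2$, $F=f_1$ and $\kappa=\hbar d_1$, we get $Z_1(z)=K_\nu(2\sqrt z/\kappa)$ with $\nu=(\alpha_1,\mu)/\kappa$, where $K_\nu$ is the Macdonald function. For $z<0$, (\ref{formula}) is then the formula of \cite{BCGL} for the inverse localization length. For $\fg=\mathfrak{sp}_{2n}$, the top exponent of the $2n$-dimensional system (\ref{sde}) is given by a solution of (\ref{fg}) in the $(2n+1)$-dimensional module of $\mathfrak{so}_{2n+1}$.
\end{example}

\begin{remark}
Let $e'$ be a nilpotent element of even depth which has a reducing subalgebra $\fq$, in the sense of \cite{EKV}, such that the projection of $e'$ to $\fq$ is principal. By \cite[\S4]{EKV}, this covers all classical cases except one family in $\mathfrak{so}_n$. A generic cyclic element, associated with $e'$, is conjugate to the sum of a cyclic element of $\fq$ and a nilpotent element commuting with $\fq$. The latter contributes only polynomial growth. So, for white noise in the Cartan subalgebra of $\fq$, Theorem \ref{main} applied to the simple factors of $\fq$ gives all Lyapunov exponents. We do not treat the remaining nilpotent classes.
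\end{remark}

\section{The density of states}\label{s5}

Let $n_i(s;L)$ be the number of eigenvalues $z$ of colour $i$ on $[0,L]$ with $|z|\le s$, counted with multiplicity. For $s>0$ put
$$N_i(s)=\frac{\hbar d_i}{\pi}\,\Big|\Im\frac{zZ_i'(z)}{Z_i(z)}\Big|,\qquad z=-\eps_is .$$

\begin{theorem}\label{dos}
Let $\mu$ be dominant.
\begin{enumerate}
\item[(a)] $n_i(s;L)/L\to N_i(s)$ in probability. The mean measure in Theorem \ref{gamma} is $d\bar\nu_i=N_i(s)\,ds/s$.
\item[(b)] $N_i>0$, and $\hbar d_i\,sN_i'(s)=(\alpha_i,\gamma(-\eps_is))\,N_i(s)$.
\item[(c)] If $\mu=0$, then, as $z\to0$ and $s\to0$,
$$\gamma(z)\sim\frac{2\hbar\rho}{\log(1/|z|)},\qquad N_i(s)\sim\frac{2\hbar(\rho,\omega_i)}{\log^2s}.$$
\end{enumerate}
\end{theorem}

\begin{proof}
(a) The formula for $\bar\nu_i$ follows from Theorem \ref{main} by Stieltjes inversion. By (\ref{scale}), the entire function $\Delta_i(z;L,0)$ has order at most $1/h<1$. So Hadamard's theorem gives
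$$\log\frac{\Delta_i(z;L,0)}{\Delta_i(0;L,0)}=\int_0^\infty k_z^i(s)\,n_i(s;L)\,\frac{ds}s .$$
We have $0\le m_i(0;x,0)\le m_i(z_0;x,0)$ for every $z_0$ with $\eps_iz_0>0$. Hence, by Propositions \ref{pos}(c) and \ref{mean}, the left-hand side divided by $L$ tends to $M_i(z)$. Therefore the measures $n_i(s;L)\,ds/(Ls)$ tend vaguely to $\bar\nu_i$ in probability. Since $n_i$ is monotone in $s$ and $N_i$ is continuous, (a) follows.

(b) By (\ref{Ti}), the function $T_i$ is real on the half-line $\eps_iz<0$, and so are the $M_j$ with $j\sim i$. Taking imaginary parts in the definition of $T_i$, we get $d_i\,\partial\Im M_i=(\alpha_i,\gamma)\Im M_i$, which is the required equation. By Lemma \ref{infty} we have $M_i\ne0$, so $N_i$ is not identically zero. Being a solution of a linear first order equation, it vanishes nowhere.

(c) For $\mu=0$, equation (\ref{fg}) has a fundamental solution $H(z)z^{-\check e/\hbar}$, where $H$ is holomorphic and $H(0)=1$. Hence, in the closed upper half-plane,
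$$Z_i=R_i(\log\eps_iz)+O(|z|^{1/2}),$$
where $R_i$ is a polynomial, and this expansion may be differentiated. We have $R_i\ne0$, because $M_i\to0$ as $\eps_iz\to+0$. Let $k_i=\deg R_i$. Then
\begin{equation}\label{small}
M_i=-\hbar d_i\,(R_i'/R_i)(\log\eps_iz)+O(|z|^{1/2}).
\end{equation}
Thus $\gamma(z)=\gamma_0/\log(1/|z|)+O(\log^{-2}|z|)$, where $(\omega_i,\gamma_0)=\hbar d_ik_i$. By (b), $N_i(s)$ is of exact order $|\log s|^{-(\alpha_i,\gamma_0)/\hbar d_i}$. In particular $k_i\ne0$, for otherwise (\ref{small}) would give $N_i=O(s^{1/2})$.

Since $M_i$ is real for $\eps_iz>0$, the rational function $R_i'/R_i$ has real coefficients. Substituting $\log\eps_iz=\log s\pm\pi\sqrt{-1}$ in (\ref{small}), we find $N_i(s)\sim\hbar d_ik_i/\log^2s$. Comparison of the two exponents gives $(\alpha_i,\gamma_0)=2\hbar d_i$ for all $i$, that is, $\gamma_0=2\hbar\rho$. Both formulas follow.
\end{proof}

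\end{document}
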